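\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\chimax}{\chi_{\max}}
\newcommand{\Mint}{M_{\mathsf{int}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Reduce}{\textnormal{\textsc{Reduce}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{remarks}{Remarks}

\title{Matroid-Intersection Coloring: The Greedy Bound for $k$ Matroids\\
and an Asymptotically Optimal Algorithm for Two}
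\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M_1,\dots,M_k$ be matroids on the same $n$ elements, and let $\chimax$ be the largest of their chromatic numbers. We prove that the elements can be partitioned into $1+\sum_i(\chi(M_i)-1)$ common independent sets. This bound is attained by affine spaces. It improves the previous bound $(2k-1)\chimax$ and proves the conjecture of Aharoni, Berger, Guo and Kotlar that $k\chimax$ colors suffice. Such a coloring can be found in polynomial time for matroids given by matrices. For matroids given by oracles, we find an $O(k)\chimax$-coloring in expected polynomial time. Earlier algorithms used $k(k-1)\chimax$ colors, or required $\chimax=\Omega(k\log n)$.

For two matroids, we give a deterministic polynomial-time algorithm that uses $\chimax+O(\chimax^{2/3})$ colors. The best previous bound depending only on $\chimax$ was $2\chimax$, even nonconstructively. This proves the Aharoni--Berger conjecture asymptotically, and it improves the error term in the covering version of Rota's Basis Conjecture.
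\end{abstract}

\section{Introduction}

An instance of \emph{$k$-matroid-intersection coloring} consists of loopless matroids $M_1,\dots,M_k$ on a set $U$ of $n$ elements. A \emph{$q$-coloring} partitions $U$ into at most $q$ sets, each independent in every $M_i$. The least possible $q$ is denoted $\chi(\Mint)$, where $\Mint=\bigcap_i M_i$. It is at least $\chimax=\max_i\chi(M_i)$. While $\chimax$ is efficiently computable~\cite{Edmonds}, computing $\chi(\Mint)$ is hard already for $k=2$~\cite{BS}. One therefore asks how close to $\chimax$ a coloring can be guaranteed to come, and how close an efficient algorithm can get. We consider two regimes.

\begin{itemize}[leftmargin=*]
\item \textbf{Any number of matroids.}
If each $M_i$ is a partition matroid with unit capacities, greedy coloring uses at most
\[
D:=1+\sum_{i=1}^k\bigl(\chi(M_i)-1\bigr)\ \le\ k\chimax-k+1
\]
colors. We call $D$ the \emph{greedy bound}. Arndt, Moseley, Pruhs and Zlatin~\cite{AMPZ} achieve it when one of the matroids is arbitrary and the others are partition matroids. For general matroids, the best known bounds come from topology.

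\begin{theorem}[\cite{AB,BG,ABGK}]
For $k=2$ we have $\chi(\Mint)\le\chi(M_1)+\chi(M_2)$. For every $k$ we have $\chi(\Mint)\le(2k-1)\chimax$.
\end{theorem}

\begin{conjecture}[Aharoni, Berger, Guo and Kotlar~\cite{ABGK}]\label{conj:k}
$\chi(\Mint)\le k\chimax$.
\end{conjecture}

The first efficient algorithm for general matroids with a ratio independent of $n$ is due to Arndt, Moseley, Pruhs, Swamy and Zlatin.

\begin{theorem}[\cite{AMPSZ}]\label{thm:old}
For $k\ge2$, a $k(k-1)\chimax$-coloring can be computed in deterministic polynomial time.
\end{theorem}

They ask whether algorithms can match, or nearly match, the topological bounds. Adamczyk, Arndt, Moseley, Pruhs and Zlatin~\cite{AAMPZ} have since obtained $O(k)\chimax$ colors under the hypothesis $\chimax\ge Ck\log(2nk)$.

\begin{question}\label{q1}
Does the greedy bound hold for all matroids? Can $O(k)\chimax$ colors be achieved efficiently for every value of $\chimax$?
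\end{question}

\item \textbf{Two matroids.}
Here almost no loss is expected. Aharoni and Berger conjectured the following, in a slightly stronger form.

\begin{conjecture}[\cite{AB}]\label{conj:AB}
$\chi(M_1\cap M_2)\le\chimax+1$.
\end{conjecture}

The best-known instances come from Rota's Basis Conjecture. There $M_1$ has rank $r$, the set $U$ consists of $r$ disjoint bases, and $M_2$ allows one element from each of these bases. Rota's conjecture says that $r$ colors suffice, and Montgomery and Sauermann~\cite{MS} proved that $(1+o(1))r$ do. For two arbitrary matroids, \cite{AMPSZ} gives a randomized algorithm using $(1+\eps)\chimax$ colors when $\chimax\ge C\eps^{-5}\log n$. This amounts to $\chimax+O(\chimax^{4/5}\log^{1/5}n)$ colors. It does not improve on $2\chimax$ when $n$ is very large compared with $\chimax$.

\begin{question}\label{q2}
Is $\chi(M_1\cap M_2)\le(1+o(1))\chimax$ as $\chimax\to\infty$, uniformly in $n$?
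\end{question}
\end{itemize}

\subsection{Our Contributions}

We answer both questions affirmatively. Our first theorem concerns Question~\ref{q1}.

\begin{theorem}[\textbf{$k$ matroids}]\label{thm:k}
Let $M_1,\dots,M_k$ be loopless matroids on $U$.
\begin{enumerate}[(a),itemsep=0pt]
\item We have $\chi(\Mint)\le D$. More generally, if every element has a list of $D$ colors, then there is a coloring that gives every element a color from its list.
\item If the matroids are given by matrices, each over the rationals or a finite field, then a $D$-coloring can be computed in deterministic polynomial time.
\item If the matroids are given by independence oracles, then an $O(D)$-coloring can be computed by a randomized algorithm in expected time polynomial in $n$ and $k$.
\end{enumerate}
\end{theorem}

Part (a) proves Conjecture~\ref{conj:k}. When $\chimax\le k$, it also gives the stronger bound $(k-1)\chimax+1$ conjectured in~\cite{ABGK}. For every prime power $\chimax$, it holds with equality for infinitely many $k$; see the remarks closing Section~\ref{sec:k}. Part (c) improves the approximation ratio in Theorem~\ref{thm:old} from $k(k-1)$ to $O(k)$, without the hypothesis of~\cite{AAMPZ}.

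Our second theorem answers Question~\ref{q2} constructively.

\begin{theorem}[\textbf{Two matroids}]\label{thm:two}
Given independence oracles for two loopless matroids, a coloring with at most $\chimax+125\,\chimax^{2/3}$ colors can be computed in deterministic polynomial time.
\end{theorem}

Thus $(1+\eps)\chimax$ colors suffice once $\chimax\ge(125/\eps)^3$. Compared with~\cite{AMPSZ}, this removes the dependence on $n$, lowers the exponent from $4/5$ to $2/3$, and needs no randomness. In Rota's setting, any common independent set extends to a transversal basis, by augmenting from each basis that it misses. This gives the following.

\begin{corollary}
Any $r$ disjoint bases of a rank-$r$ matroid can be covered by at most $r+125r^{2/3}$ transversal bases, and such a cover can be found in deterministic polynomial time.
\end{corollary}

Two natural goals remain open. We do not prove Conjecture~\ref{conj:AB} exactly, and we do not achieve exactly $D$ colors in polynomial time in the oracle model. We have also not optimized constants. The one in Theorem~\ref{thm:k}(c) is $2^{18}$, so the gains of our two oracle algorithms over Theorem~\ref{thm:old} are asymptotic, in $k$ and in $\chimax$ respectively.

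\section{Technical Overview}

\subsection{Coloring $k$ Matroids: Theorem~\ref{thm:k} (see Section~\ref{sec:k})}

We would like to color the elements one at a time, with $M_i$ forbidding at most $\chi(M_i)-1$ colors at each step. Forbidding only the colors that close a circuit does not work, since a late element may be spanned by every color class. Nor can one replace $M_i$ in advance by a partition matroid of comparable chromatic number~\cite{AKKO,LMP}.

We instead simplify $M_i$ in response to the colors chosen. Each set $S$ of uncolored elements has a budget of $\chi(M_i)r_i(S)$. This budget pays for $|S|$ and for the rank that $S$ has lost to each color class. When a budget is exhausted, we replace the matroid by its restriction to $S$ and its contraction by $S$. This is the refinement operation of Linhares, Olver, Swamy and Zenklusen~\cite{LOSZ}, also used in~\cite{AMPSZ}. Protecting endangered elements by contracting them also appears in online contention resolution~\cite{FSZ}. The new ingredient is the budget function.

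That function need not be submodular, and we do not know how to find its exhausted sets efficiently. For represented matroids, a tensor product takes its place. For oracle matroids, we use a local search modeled on Haxell's alternating trees~\cite{Haxell} and their algorithmic versions~\cite{Annamalai,GH}. To recolor some elements, we reserve candidate colors for them and recursively move away most of the elements that obstruct these candidates. The difficulty is that the few remaining obstructions might block every candidate. We prevent this by starting with all candidates and repeatedly discarding a random half, clearing obstructions at every scale. The analysis resembles the halving construction of $\eps$-approximations~\cite{Matousek}.

\subsection{Coloring Two Matroids: Theorem~\ref{thm:two} (see Section~\ref{sec:two})}

We keep the outer loop of~\cite{AMPSZ}: remove $p$ common independent sets so that the maximum density $|S|/r_i(S)$ falls by almost $p$, repeat, and finish with Theorem~\ref{thm:old}. In~\cite{AMPSZ} these sets are random, and the $\log n$ comes from a union bound over flats. We choose them by iterative rounding. Independence is imposed as a hard constraint. The density of the remainder is a soft constraint, which we drop, as in the Beck--Fiala theorem~\cite{BF}, wherever it involves few undecided elements.

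For this to work, the hard constraints must leave a number of degrees of freedom proportional to the number of fractional variables. The only obstacles are long alternating paths and cycles, which can be broken by discarding an occasional element, as in~\cite{AFK,CVZ}. But the discarded elements must themselves have low density in both matroids. We therefore make the choice of which element to discard fractional, and round it along with everything else.

\section{Preliminaries and notation}

We write $[q]=\{1,\dots,q\}$ and $y(S)=\sum_{e\in S}y_e$, and $\one_S$ for the indicator vector of $S$. The rank function of a matroid $N$ is $r_N$, and that of $M_i$ is $r_i$. The matroid polytope is $P(N)=\{x\ge0: x(S)\le r_N(S)\text{ for all }S\}$. See~\cite{Schrijver} for standard matroid theory. We often use the \emph{exchange property}: if $a\in\spn(S+b)\setminus\spn(S)$, then $b\in\spn(S+a)$.

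\begin{fact}[\cite{Edmonds}]\label{fact:edmonds}
For a loopless matroid $N$, we have $\chi(N)=\max_{S\ne\emptyset}\lceil |S|/r_N(S)\rceil$.
\end{fact}

To \emph{split} $N$ along $S$ is to replace it by the restriction $N|S$ and the contraction $N/S$. A \emph{refinement} of $N$ is a family of matroids, called \emph{blocks}, obtained by repeated splitting. We use the same letter for a block and its ground set. Submodularity gives $r_N(A)\ge r_{N|S}(A\cap S)+r_{N/S}(A\setminus S)$, and hence the following.

\begin{fact}\label{fact:refine}
For any refinement of $N$ and any set $A$, we have $r_N(A)\ge\sum_B r_B(A\cap B)$, where the sum is over the blocks. In particular, a union of independent sets, one from each block, is independent in $N$.
\end{fact}

\section{$k$-Matroid-Intersection Coloring: Proof of Theorem~\ref{thm:k}}\label{sec:k}

\subsection{The Greedy Bound}

Fix a finite set $C$ of colors. In the following definition, $R$ is the set of uncolored elements, and $N_c$ describes which subsets of $R$ may still be added to color $c$.

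\begin{definition}[\textbf{State}]\label{def:state}
Let $d\ge1$ be an integer. A \emph{$d$-state} on $R$ consists of matroids $N$ and $(N_c)_{c\in C}$ on $R$, possibly with loops, such that
\begin{enumerate}[(i),itemsep=0pt]
\item each function $g_c=r_N-r_{N_c}$ is nondecreasing under inclusion; and
\item $f(S):=d\,r_N(S)-|S|-\sum_{c\in C}g_c(S)\ge0$ for all $S\subseteq R$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:step}
Let $(N,(N_c))$ be a $d$-state on $R$, and let $e\in R$. For all but at most $d-1$ colors $a\in C$, there is a $d$-state $(N',(N'_c))$ on $R-e$ such that
\begin{itemize}[itemsep=0pt]
\item if $I$ is independent in $N'_a$, then $I+e$ is independent in $N_a$; and
\item for $c\ne a$, every independent set of $N'_c$ is independent in $N_c$.
\end{itemize}
\end{lemma}

Before proving the lemma, we deduce the greedy bound from it.

\begin{proof}[Proof of Theorem~\ref{thm:k}(a)]
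Let $C$ be the union of the lists. For each $i$, we maintain a $\chi(M_i)$-state on the uncolored elements. Initially all of its matroids equal $M_i$, which is a state by Fact~\ref{fact:edmonds}. Process the elements in any order. For the next element $e$, Lemma~\ref{lem:step} excludes at most $\sum_i(\chi(M_i)-1)=D-1$ colors in total. Give $e$ a color from its list that is not excluded, and update all $k$ states by the lemma.

By backward induction, for every state that occurs, the elements of $R$ that eventually receive color $c$ are independent in $N_c$. For the initial states, this says that every color class is independent in every $M_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We use induction on $|R|$.

Suppose first that $f(S)=0$ for some $S$ with $\emptyset\ne S\subsetneq R$. Restricting all the matroids to $S$ gives a $d$-state on $S$. Contracting $S$ in all of them replaces $g_c(A)$ by $g_c(A\cup S)-g_c(S)$, and $f(A)$ by $f(A\cup S)-f(S)=f(A\cup S)$. So this gives a $d$-state on $R\setminus S$. Apply the induction hypothesis to whichever of the two states contains $e$. For each color $a$ that it allows, take the direct sum of the resulting state with the other state, matroid by matroid. The functions $g_c$ and $f$ add under direct sums, so we obtain a $d$-state on $R-e$. The two independence conditions follow from Fact~\ref{fact:refine}.

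Otherwise, since $f$ is integer-valued,
\begin{equation}\label{eq:slack}
f(S)\ge1\qquad\text{for every nonempty }S\subseteq R-e.
\end{equation}
Each $g_c$ is nonnegative by (i). Hence $f(\{e\})\ge0$ implies $r_N(\{e\})=1$ and $\sum_c g_c(\{e\})\le d-1$. In other words, $e$ is a loop in at most $d-1$ of the matroids $N_c$. Exclude these colors. For any other color $a$, put
\[
N'=N\setminus e,\qquad N'_a=N_a/e,\qquad N'_c=N_c\setminus e\quad(c\ne a).
\]
The independence conditions are immediate. On subsets $S$ of $R-e$, the functions $g_c$ with $c\ne a$ are unchanged. The value $g_a(S)$ increases by one if $S$ spans $e$ in $N_a$, and is unchanged otherwise. This increment is nondecreasing in $S$, so (i) holds. It vanishes for $S=\emptyset$ and is always at most one, so (ii) follows from~\eqref{eq:slack}.
\end{proof}

\subsection{Represented Matroids}

\begin{proof}[Proof of Theorem~\ref{thm:k}(b)]
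Consider one matroid $M_i$, represented by vectors $(v_e)_{e\in U}$, and let $d=\chi(M_i)\le D$. Choose distinct scalars $\alpha_1,\dots,\alpha_D$. If the field is too small for this, first pass to an extension field with between $D$ and $D^2$ elements. Put $w_c=(1,\alpha_c,\dots,\alpha_c^{d-1})$, so that any $d$ of the vectors $w_c$ form a basis.

Call a map $\sigma:U\to[D]$ \emph{good for $M_i$} if the $n$ vectors $v_e\otimes w_{\sigma(e)}$ are linearly independent. The color classes of a good map are independent in $M_i$. Every coloring of $M_i$ with colors in $[d]$ is good, so a good map can be computed by matroid partitioning~\cite{Edmonds}.

Let $\sigma$ be good and let $e\in U$. We claim that all but at most $d-1$ choices of a color for $e$ keep $\sigma$ good. Otherwise, the span of the other $n-1$ vectors contains $v_e\otimes w_c$ for $d$ different colors $c$. It then contains $v_e\otimes w_{\sigma(e)}$, a contradiction.

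Now start with a good map $\sigma_i$ for each $M_i$. For each element $e$ in turn, at most $D-1$ colors are ruled out. So Gaussian elimination finds a color $c$ such that setting $\sigma_i(e)=c$ for all $i$ keeps all $k$ maps good. At the end the maps coincide, and they give a $D$-coloring.
\end{proof}

\subsection{Oracle Matroids via Local Search and Random Halving}

Let $A=2^{15}$, and let $q$ be the least power of two with $q\ge2(A+4)D$. Then $q<2^{18}D$. Write $q=A2^{J-1}$. We will compute a $q$-coloring.

Let $M'_i$ be the direct sum of $q$ copies of $M_i$, on the set $U\times[q]$ of element--color \emph{pairs}. For a set $Z$ of pairs, let $\spn_i(Z)$ be its span in $M'_i$, and let $\Sp(Z)=\bigcup_i\spn_i(Z)$. The set $\spn_i(Z)$ contains $Z$, and it has size at most $\chi(M_i)|Z|$ by Fact~\ref{fact:edmonds}. Therefore
\begin{equation}\label{eq:span}
|\Sp(Z)|\le D|Z|.
\end{equation}

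The algorithm maintains a partial coloring $T$, initially empty. This is a set of pairs that has at most one pair for each element and is independent in every $M'_i$. Given a set $X$ of reserved pairs, define the set of \emph{obstructions}
\[
Y(X)=\{y\in T:\ y\in\Sp((T-y)\cup X)\}.
\]
Let $H(X)\subseteq U$ consist of the uncolored elements and the elements whose pair lies in $Y(X)$. Both sets depend on the current $T$, and both are nondecreasing in $X$.

A pair $x=(e,c)$ is \emph{$X$-safe} if $x\notin\Sp(T\cup X)$. It is then also safe for every subset of $X$. To \emph{insert} it, we remove the pair of $e$ from $T$, if there is one, and add $x$. The result is again a partial coloring.

\begin{claim}\label{cl:safe}
\begin{enumerate}[(i),itemsep=0pt]
\item Inserting an $X$-safe pair $(e,c)$ adds nothing to $Y(X)$ or $H(X)$, and afterwards $e\notin H(X)$.
\item If $X'\subseteq X$, $x\in X$ and $x\in\Sp(T\cup X')$, then $x\in\Sp(Y(X)\cup X')$.
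\end{enumerate}
\end{claim}

\begin{proof}
(i) Let $T$ be the partial coloring before the insertion of $x=(e,c)$. Since $x$ is safe, it does not become an obstruction, so afterwards $e\notin H(X)$. If some $y\in T$ becomes a new obstruction, then for some $i$ it lies in $\spn_i((T-y)\cup X+x)$ but not in $\spn_i((T-y)\cup X)$. The exchange property gives $x\in\spn_i(T\cup X)$, a contradiction.

(ii) Choose $i$ and a minimal $W\subseteq T$ with $x\in\spn_i(W\cup X')$. By minimality and the exchange property, each $y\in W$ lies in $\spn_i((W-y)\cup X'+x)$. Hence $W\subseteq Y(X)$.
\end{proof}

The following procedure takes a power of two $s$ and a set $X$ with $|X|\le As$. It makes only $X$-safe insertions, and it returns with $|H(X)|<s$.

\medskip
\noindent\fbox{\begin{minipage}{0.96\linewidth}
\textbf{Algorithm 1:} $\Reduce(X,s)$
\begin{enumerate}[itemsep=0pt,topsep=3pt]
\item If $s>n$, return. Otherwise call $\Reduce(X,2s)$.
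\item While $|H(X)|\ge s$, perform the following \emph{round}.
\begin{enumerate}[(a),itemsep=0pt,topsep=0pt]
\item Let $H$ be the current set $H(X)$, and put $P_J=H\times[q]$.
\item For $j=J,J-1,\dots,0$, call $\Reduce(X\cup P_j,2^{j+1}s)$. After this call, if $j\ge1$, divide $P_j$ arbitrarily into sets of size two, and form $P_{j-1}$ by keeping one member of each, uniformly and independently.
\item While $P_0$ contains an $X$-safe pair $(e,c)$ with $e$ in the current set $H(X)$, insert it.
\end{enumerate}
\end{enumerate}
\end{minipage}}
\medskip

Every recursive call reserves a superset of $X$. So all insertions are $X$-safe, and $H(X)$ only shrinks. In each round we therefore have $s\le|H|<2s$. Since $|P_j|=|H|A2^{j-1}$, this gives
\begin{equation}\label{eq:P}
As2^{j-1}\le|P_j|\le As2^j .
\end{equation}
In particular $|X\cup P_j|\le A2^{j+1}s$, as the recursive calls require.

\begin{lemma}\label{lem:round}
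Conditioned on everything that precedes it, a round ends with $|H(X)|<s$ with probability at least $9/10$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:k}(c)]
When $\Reduce(\emptyset,1)$ returns, every element is colored. Let $t(s)$ be the worst-case expected number of calls with second argument at most $n$ that arise from a call $\Reduce(X,s)$, including that call itself. Thus $t(s)=0$ for $s>n$. We prove $t(s)\le3(n/s)^2$ by downward induction, which also shows that all calls terminate almost surely. By Lemma~\ref{lem:round}, a call performs at most $10/9$ rounds in expectation. So for $s\le n$,
\[
t(s)\le1+t(2s)+\frac{10}9\sum_{j\ge1}t(2^js)
\le1+3\Bigl(\frac14+\frac{10}{27}\Bigr)\frac{n^2}{s^2}\le\frac{3n^2}{s^2}.
\]
The expected total number of rounds is therefore $O(n^2)$. Since $q=O(kn)$, each round takes polynomial time outside its recursive calls.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
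Let $T_j$ and $Y_j$ be the values of $T$ and $Y(X\cup P_j)$ just after the call with index $j$ in step~2(b). Then $|Y_j|<2^{j+1}s$. When the next call starts we have $Y(X\cup P_{j-1})\subseteq Y_j$, and this set only shrinks during that call, by Claim~\ref{cl:safe}(i). Hence the sets $W_j=P_j\cup Y_j$ satisfy
\[
W_0\subseteq W_1\subseteq\dots\subseteq W_J,\qquad |W_j|\le(A+2)2^js .
\]

A \emph{test of level $j$} is a set of the form
\[
G=(H'\times[q])\setminus\Sp(X\cup Z),\qquad H'\subseteq H,\quad|H'|\ge s,\quad Z\subseteq W_j,\quad|Z|\le4s .
\]
By~\eqref{eq:span}, every test satisfies $|G|\ge qs-D(A+4)s\ge qs/2\ge|P_J|/4$. The number of tests of level $j$ is at most
\[
2^{2s}\Bigl(\frac{\mathrm e(A+2)2^j}{4}\Bigr)^{4s}\le2^{4s(15+j)}\le\exp\bigl((42+3j)s\bigr).
\]

For $j\ge1$, the tests of level $j$ are determined before $P_j$ is halved. Put $\delta_j=2^{-j/3}/16$. For each such test, Hoeffding's inequality and~\eqref{eq:P} give
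\[
\Pr\left[\frac{|G\cap P_{j-1}|}{|P_{j-1}|}<\frac{|G\cap P_j|}{|P_j|}-\delta_j\right]
\le\exp\bigl(-2\delta_j^2|P_{j-1}|\bigr)\le\exp\bigl(-64s2^{j/3}\bigr).
\]
We have $64\cdot2^{j/3}\ge64+14j$. So the probability that this event occurs for some $j\ge1$ and some test of level $j$ is at most $\sum_{j\ge1}\exp(-22-11j)<1/10$. Suppose that it never occurs. A test of level $0$ is a test of every level, and $\sum_{j\ge1}\delta_j<1/4$. Hence every test of level $0$ meets $P_0$.

Assume that the round ends with $H'=H(X)$ of size at least $s$. Let $K\subseteq P_0$ be the set of pairs inserted in step~2(c). Each insertion removes an element from $H(X)$, so $|K|<2s$. Thus $H'$ and $Z=Y_0\cup K$ define a test of level $0$. So there is a pair $x\in P_0\cap(H'\times[q])$ with $x\notin\Sp(X\cup Y_0\cup K)$. Apply Claim~\ref{cl:safe}(ii) to the partial coloring $T_0$, the reserved set $X\cup P_0$ and its subset $X\cup K$. It gives $x\notin\Sp(T_0\cup X\cup K)$. The final $T$ is contained in $T_0\cup K$, so $x$ is $X$-safe. Then step~2(c) would not have stopped, a contradiction.
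\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}[itemsep=2pt]
\item The greedy bound can be attained. Let $p$ be a prime power and $U=\mathbb F_p^m$. For each of the $k=(p^m-1)/(p-1)$ directions, take the partition matroid allowing one point from each line in that direction. Each has chromatic number $p$. Any two points lie on a line, so $\chi(\Mint)=p^m=1+k(p-1)=D$. This also shows that the order of the bound in part (c) cannot be improved.
\item Garami~\cite{Garami} constructs two matroids whose intersection is $2$-colorable but needs lists of size $3$. By part (a), no $2$-colorable intersection of two matroids needs longer lists.
\end{enumerate}
\end{remarks}

\section{Two-Matroid-Intersection Coloring: Proof of Theorem~\ref{thm:two}}\label{sec:two}

Define the \emph{density} of a set $E\subseteq U$ by
\[
\rho(E)=\max_{i\in\{1,2\}}\ \max_{\emptyset\ne S\subseteq E}\frac{|S|}{r_i(S)},\qquad\rho(\emptyset)=0 .
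\]
By Fact~\ref{fact:edmonds}, $\lceil\rho(E)\rceil$ is the larger of $\chi(M_1|E)$ and $\chi(M_2|E)$. Section~\ref{sec:back} sets up the rounding framework, Section~\ref{sec:alg} states the algorithm, and Section~\ref{sec:ana} analyzes it.

\subsection{Background on Iterative Refinement}\label{sec:back}

We use the method of~\cite{LOSZ} with scaled matroid polytopes. Let $B$ be a loopless block and $\lambda>0$. A vector $y\ge0$ \emph{fits $B$ at scale $\lambda$} if $y(S)\le\lambda r_B(S)$ for all $S\subseteq B$. It suffices to check this for flats. A set is \emph{tight} if equality holds, and $B$ is \emph{full} if its ground set is tight.

If a nonempty proper flat $S$ is tight, we may split $B$ along $S$. Both new blocks are loopless, because $S$ is a flat. The vector $y$ fits both, because $S$ is tight. We call $B$ \emph{reduced} if it has no such flat. If $B$ is reduced, then $y$ still fits $B$ after any sufficiently small change that keeps $y$ nonnegative and, in case $B$ is full, preserves $y(B)$.

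Our procedures alternate between splitting until all blocks are reduced and \emph{moving} as far as the constraints allow in a direction that satisfies certain linear equations. To \emph{release} a block is to stop enforcing its constraints and stop splitting it. We account for released blocks as follows.

\begin{claim}\label{cl:release}
Consider a refinement of $M_i|E$ into loopless blocks, and let $F\subseteq E$. Suppose that for each block $B$ there is a vector $y$ that fits $B$ at scale $\lambda$ and has $y_e\ge1$ for all but at most $b$ elements $e\in F\cap B$. Then $|S|\le(\lambda+b)r_i(S)$ for all $S\subseteq F$.
\end{claim}

\begin{proof}
If $S\cap B\ne\emptyset$, then $|S\cap B|\le y(S\cap B)+b\le(\lambda+b)r_B(S\cap B)$, since $B$ is loopless. Sum over the blocks and use Fact~\ref{fact:refine}.
\end{proof}

\subsection{Algorithm}\label{sec:alg}

The algorithm has two subroutines, both deterministic and polynomial-time. The first gives each color its own supply of elements. The second selects the color classes.

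\begin{lemma}[\textbf{Partitioning}]\label{lem:part}
Given $E\subseteq U$ and an integer $p$ with $1\le p\le|E|$, one can partition $E$ into sets $E_1,\dots,E_p$ with $\rho(E_c)\le\rho(E)/p+4$ for all $c$.
\end{lemma}

\begin{lemma}[\textbf{Rounding}]\label{lem:rounding}
Let $N_1,N_2$ be loopless matroids on $E\subseteq U$, let $x^0\in P(N_1)\cap P(N_2)$ be rational, and let $\ell\ge1$ be an integer. Suppose that $\one-(1-1/\ell)x^0$ fits both $M_1|E$ and $M_2|E$ at a rational scale $\lambda$. Then one can find a common independent set $I$ of $N_1$ and $N_2$ with $\rho(E\setminus I)\le\lambda+36\ell$.
\end{lemma}

\noindent\fbox{\begin{minipage}{0.96\linewidth}
\textbf{Algorithm 2:} Coloring two matroids
\begin{enumerate}[itemsep=0pt,topsep=3pt]
\item Set $E=U$. While $\rho:=\rho(E)\ge82^3$, do the following.
\begin{enumerate}[(a),itemsep=0pt,topsep=0pt]
\item Put $\ell=\lfloor\rho^{1/3}\rfloor$ and $p=\ell^2$. Compute $E_1,\dots,E_p$ by Lemma~\ref{lem:part}.
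\item Compute $I$ by Lemma~\ref{lem:rounding}, with $N_i=\bigoplus_{c\in[p]}M_i|E_c$ and $x^0=\one/(\rho/p+4)$.
\item Output the color classes $I\cap E_1,\dots,I\cap E_p$, and replace $E$ by $E\setminus I$.
\end{enumerate}
\item Color $E$ with at most $2\lceil\rho(E)\rceil$ further colors, using Theorem~\ref{thm:old}.
\end{enumerate}
\end{minipage}}

\subsection{Analysis (Proof of Theorem~\ref{thm:two})}\label{sec:ana}

We first count the colors, assuming the two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Consider one iteration. Lemma~\ref{lem:part} gives $x^0\in P(N_1)\cap P(N_2)$. By the definition of $N_i$, each set $I\cap E_c$ is independent in both $M_1$ and $M_2$. The constant vector $\one-(1-1/\ell)x^0$ fits both $M_i|E$ at scale
\[
\lambda=\rho-p\Bigl(1-\frac1\ell\Bigr)\frac{\rho}{\rho+4p}
\le\rho-p\Bigl(1-\frac1\ell\Bigr)\Bigl(1-\frac4\ell\Bigr)\le\rho-\ell^2+5\ell,
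\]
where we used $p/\rho\le1/\ell$. By Lemma~\ref{lem:rounding} and $\ell\ge82$, the new density $\rho'$ satisfies
\[
\rho-\rho'\ge\ell^2-41\ell\ge\ell^2/2 .
\]
Let $\Phi(t)=t+125t^{2/3}$. We have $82/\ell\le83/(\ell+1)\le83\rho^{-1/3}$, and $\Phi'(t)\ge1+83\rho^{-1/3}$ for $0<t\le\rho$. So the number of colors used in the iteration is at most
\[
\ell^2\le(\rho-\rho')+41\ell\le(\rho-\rho')\Bigl(1+\frac{82}\ell\Bigr)\le\Phi(\rho)-\Phi(\rho').
\]
If the set left for step~2 is nonempty, its density satisfies $1\le\rho<82^3$. It receives at most $2\rho+2\le\rho+84\rho^{2/3}\le\Phi(\rho)$ colors. The total is therefore at most $\Phi(\rho(U))\le\Phi(\chimax)$. The running time is discussed at the end of the section.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:part}]
We maintain $x\in[0,1]^{E\times[p]}$ with $\sum_cx_{e,c}=1$ for every $e$, starting from $x_{e,c}=1/p$. For each $i\in\{1,2\}$ and $c\in[p]$, we also maintain a refinement of $M_i|E$. The vector $(x_{e,c})_{e\in E}$ fits its unreleased blocks at scale $\lambda=\rho(E)/p$. Variables that reach $0$ or $1$ are never changed again.

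Split the unreleased blocks until they are reduced, and release every block that has at most four fractional variables. Suppose that $m>0$ variables are fractional. At most $m/2$ elements have a fractional variable. Each variable belongs to two blocks, so at most $2m/5$ blocks are unreleased. Since $m/2+2m/5<m$, some nonzero direction in the fractional variables preserves the sum at every element and the sum over every unreleased block. Move in this direction until a variable becomes integral or a block ceases to be reduced, and repeat.

After $O(np)$ moves, $x$ is integral and all blocks are released. Put $E_c=\{e:x_{e,c}=1\}$. At most four variables of a block change after its release. So Claim~\ref{cl:release} applies to $E_c$ with $b=4$, using for each block the vector at the time of its release.
\end{proof}

\subsubsection*{Proof of Lemma~\ref{lem:rounding}}

We maintain a vector $x\in[0,1]^E$, initially $x^0$. An element $e$ is \emph{live} if $0<x_e<1$, and \emph{dead} otherwise. The value $x_e$ of a dead element never changes. We maintain three further structures.

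\paragraph{Hard blocks.}
These are derived from $N_1$ and $N_2$, and $x$ fits them at scale $1$. Besides splitting them, we delete elements with $x_e=0$ and then contract elements with $x_e=1$. The vector $x$ still fits afterwards, and it is positive on the remaining elements, so the blocks stay loopless. Full blocks stay full under all these operations.

A nonempty full block of live elements has at least two elements. If it has exactly two, we call it a \emph{link}. A link $\{e,e'\}$ has rank one and satisfies $x_e+x_{e'}=1$. The procedure will \emph{cut} some links, after which they count neither as links nor as hard blocks. Let $\Gamma$ be the multigraph whose vertices are the live elements and whose edges are the links. Each element lies in at most one link from each $N_i$. So the components of $\Gamma$ are paths, possibly with one vertex, and even cycles, possibly with two.

\paragraph{Groups.}
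These are disjoint sets of $2\ell$ elements; initially there are none. Each element $e$ of a group $Q$ has an additional variable $z_e\in[0,1]$, and $z(Q)=1$. A group is \emph{open} while some of these variables are fractional. Afterwards it is \emph{closed}, and its element with $z_e=1$ is \emph{discarded}. For an ungrouped element, $z_e$ stands for $x_e/\ell$. An element is \emph{active} if it is live or belongs to an open group.

\paragraph{Soft blocks.}
These form refinements of $M_1|E$ and $M_2|E$. The nonnegative vector
\[
y=\one-x+z
\]
fits each unreleased soft block at scale $\lambda$. This holds initially by hypothesis.

\medskip
The procedure repeats the following steps.
\begin{enumerate}[itemsep=2pt]
\item Remove dead elements from the hard blocks as above, and drop empty blocks. Split the hard blocks and the unreleased soft blocks until they are reduced. Release each soft block with at most $36\ell$ active elements. If no element is active, stop.
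\item While $\Gamma$ contains a path on $2\ell$ ungrouped elements, make them a group $Q$ and record the path. The new variables start at $z_e=x_e/\ell$, so $y$ does not change. Alternate links of the path partition $Q$, so $x(Q)=\ell$ and $z(Q)=1$. The new group is open.
\item Choose a nonzero direction in the live variables $x_e$ and the fractional group variables $z_e$. It must preserve $x(B)$ for each full hard block, $z(Q)$ for each open group, and $y(B)$ for each unreleased soft block. Move in this direction as far as the constraints allow.
\item For each group that has just closed and whose elements are still live, cut one link of its recorded path that contains its discarded element.
\end{enumerate}
The output $I$ consists of the elements that have $x_e=1$ and are not discarded.

A link has no nonempty proper flat, so it is never split. It persists until it is cut or its two elements die, which they do simultaneously. A link on the recorded path of a group can be cut only when that group closes. Consequently, an open group is either entirely dead, or entirely live with its recorded path present in $\Gamma$.

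\begin{claim}\label{cl:direction}
The direction required in step~3 exists.
\end{claim}

\begin{proof}
Let $a>0$ be the number of active elements, $\kappa$ the number of components of $\Gamma$, and $\omega$ the number of open groups.

We first bound $a$. A closed group with a live element had its recorded path cut into two pieces. The elements of the cut link never again lie in a hard block of the matroid that the link came from. So each piece is either dead or an end segment of a path component of $\Gamma$. A component therefore contains at most two such pieces. If it also contains $g$ open groups, then its ungrouped elements form at most $g+1$ runs. By step~2, each run has fewer than $2\ell$ elements. Thus the component has at most $2\ell(2g+3)$ elements. Each dead open group contributes another $2\ell$ active elements. Altogether,
\begin{equation}\label{eq:active}
a\le6\ell\kappa+4\ell\omega\le18\ell\,(\kappa/3+\omega).
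\end{equation}

Next we count degrees of freedom. Suppose that there are $m$ live elements and that $\pi$ components of $\Gamma$ are paths. There are then $m-\pi$ links. The sizes of the hard blocks sum to at most $2m$, so the full blocks other than links have total size at most $2\pi$. Each of them has at least three elements. Hence there are at most $m-\pi+2\pi/3=m-\pi/3$ full hard blocks.

On each of the $\kappa-\pi$ cycles, the alternating sum of the link equations vanishes, so one of these equations is redundant. The equations of the full hard blocks therefore leave a space of dimension at least $\pi/3+(\kappa-\pi)\ge\kappa/3$ in the variables $x_e$. Each open group adds at least two fractional variables and only one equation. So the hard blocks and groups together leave dimension at least $\kappa/3+\omega$, which is at least $a/(18\ell)$ by~\eqref{eq:active}.

Finally, each element lies in two soft blocks, and each unreleased soft block has more than $36\ell$ active elements. There are thus fewer than $a/(18\ell)$ unreleased soft blocks. Each imposes one homogeneous linear equation on the direction, so a nonzero solution remains.
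\end{proof}

All enforced blocks are reduced, so the move in step~3 has positive length. It ends when a variable becomes integral, a block ceases to be reduced, or a hard block becomes full. There are at most $2n$ variables, and $O(n)$ blocks are ever created. Hence the procedure stops after $O(n)$ moves. At that point $x$ is integral, every group is closed, and every soft block has been released.

\paragraph{Independence.}
Fix $i\in\{1,2\}$. Consider the elements contracted so far in blocks derived from $N_i$. These elements, together with any choice of one independent set from each current hard block and each cut link of $N_i$, form an independent set of $N_i$. Indeed, this is true initially, and it is preserved by deletion, contraction, cutting and, by Fact~\ref{fact:refine}, splitting.

At the end no hard blocks remain, so every element of $I$ was either contracted or lies in a cut link of $N_i$. Every cut link contains a discarded element. So $I$ has at most one element in it, and that element is not a loop of the link. Thus $I$ is independent in $N_i$.

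\paragraph{Density of the remainder.}
Consider a soft block $B$ at the time of its release, and an element $e\in B\setminus I$ that is inactive at that time. Then $x_e$ already has its final value. Moreover, $e$ either belongs to a closed group or will never join a group. Since $e\notin I$, either $x_e=0$, or $e$ is already discarded and $z_e=1$. In both cases $y_e\ge1$. At most $36\ell$ elements of $B$ are active. So Claim~\ref{cl:release}, with $F=E\setminus I$ and $b=36\ell$, gives $\rho(E\setminus I)\le\lambda+36\ell$. \qed

\subsubsection*{Runtime of Algorithm 2}

There are at most $n$ iterations, and each makes polynomially many moves and splits. The tight sets of a block are closed under intersection. So for each element, submodular function minimization finds the smallest tight set containing it, if there is one. The span of this set is a tight flat, and the block is reduced exactly when none of these flats is proper. Directions are found by Gaussian elimination. The length of a move and the value of $\rho(E)$ are obtained by optimizing along a line in an intersection of scaled matroid polytopes, which takes polynomial time~\cite{GLS}.

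Finally, the numbers stay small. The equations defining a direction have coefficients in $\{0,\pm1,-1+1/\ell\}$, so the direction can be taken to be an integer vector of polynomial bit length. Each move then multiplies the common denominator of the variables by an integer of polynomial bit length, with a bound that does not depend on the current point.

\end{document}
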